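\documentclass{article}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\clK}{\operatorname{cl.Kdim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hgt}{\operatorname{ht}}
\begin{document}

\title{Affine noetherian algebras with prescribed prime spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B$ be any countable commutative noetherian ring. We construct a left and
right noetherian ring $R$, generated as a ring by five elements, whose centre is
$B$ and whose two-sided ideals are exactly the extensions of the ideals of $B$.
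In particular, $R$ and $B$ have the same prime spectrum. It follows that the
lengths of chains of prime ideals in an affine noetherian algebra need not be
bounded. More precisely, over each countable field, the classical Krull
dimensions of affine noetherian domains are exactly the countable ordinals.
\end{abstract}

\section{Introduction}

Affine noetherian algebras, that is, finitely generated algebras over a field
which are left and right noetherian, are the noncommutative counterparts of
coordinate rings of affine varieties. A recurring problem has been to decide
which finiteness theorems of the commutative theory survive for them (see
\cite{GW}, \cite{MR}). Resco and Small \cite{RS} found, in positive
characteristic, such an algebra which is not finitely presented and which does
not stay noetherian when the base field is extended. Greenfeld \cite{Gr} showed
that their algebra has no finite-dimensional filtration with noetherian
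associated graded ring. In the positive direction, Bell \cite{Be} proved that
the noetherian property does survive field extensions if the base field is
uncountable and algebraically closed.

This paper concerns the finiteness of dimension: must an affine noetherian
algebra have finite classical Krull dimension? In other words, is there a bound
on the lengths of its chains of prime ideals? The answer is yes for algebras
satisfying a polynomial identity, for algebras of finite Gelfand--Kirillov
dimension and for group algebras of polycyclic groups (see \cite{KL},
\cite{MR}). Without finite generation the answer is no, even for commutative
rings, by Nagata's example \cite{N}. Gordon and Robson \cite{GR} and Gulliksen
\cite{Gu} extended that example to every ordinal. We know of no earlier affine
example. The algebra of Resco and Small is a principal ideal domain, and the
recent counterexamples \cite{J}, \cite{Sh} on noetherian rings address other
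properties.

We answer the question in the negative over every countable field, by showing
that finite generation rules out no countable commutative noetherian spectrum.
Theorem \ref{main} states that a commutative ring $B$ is countable and
noetherian if and only if it is the centre of a finitely generated noetherian
ring $R$ for which
\[
I\longmapsto IR
\]
is a bijection from the ideals of $B$ to the two-sided ideals of $R$. The ring
$R$ is a domain whenever $B$ is one, and no restriction on the characteristic is
needed. We then determine, for a countable field $k$, all the ordinals which are
classical Krull dimensions of affine noetherian $k$-algebras: they are the
countable ones (Theorem \ref{dimension}). The method does not apply to
uncountable fields, and we leave that case open (Remark \ref{uncountable}).

Two ingredients of the construction are borrowed. The use of a derivation to
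reach infinitely many elements from finitely many comes from \cite{RS}, and
infinite tensor products of generic quaternion algebras go back to K\"{o}the
\cite{Ko}. What we add is a sum of inner derivations of such a tensor product,
in which the $n$-th summand encodes both the next quaternion factor and an
arbitrary element of the centre. Commutators recover these data one step at a
time.

\section{Preliminaries}

All rings have an identity. \textit{Noetherian} means left and right
noetherian, an \textit{ideal} is two-sided, and $[x,y]=xy-yx$. We refer to
\cite{GW} and \cite{MR} for general ring theory. We use the standard fact that,
for an automorphism $\sigma$ and a derivation $\delta$ of a ring $S$, the rings
$S[s^{\pm1};\sigma]$ and $S[t;\delta]$ are noetherian if $S$ is noetherian, and
are domains if $S$ is a domain. We also use Cohen's theorem that a commutative
ring is noetherian if all its prime ideals are finitely generated.

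In a partially ordered set with the ascending chain condition, the
\textit{rank} of an element is the ordinal defined recursively by
$\rk(p)=\sup\{\rk(q)+1:q>p\}$. The \textit{classical Krull dimension} $\clK R$
of a noetherian ring $R$ is the supremum of the ranks of the elements of
$\Spec R$, ordered by inclusion. It is finite precisely when the lengths of
chains of prime ideals are bounded.

Let $B$ be a commutative ring and $V$ a set of commuting indeterminates. A
polynomial in $B[V]$ is \textit{primitive} if its coefficients generate the unit
ideal. The primitive polynomials form a multiplicatively closed set of
non-zero-divisors, and the localization of $B[V]$ at this set is the
\textit{Nagata ring} $B(V)$ (see \cite{N}). It is the union of the subrings
$B(W)$ with $W\subseteq V$ finite, and it has the following standard properties.

(N1) If $W\subseteq V$, then $B(V)=B(W)(V\setminus W)$. In particular, $B(V)$
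contains the polynomial ring $B(W)[V\setminus W]$.

(N2) If $I$ is an ideal of $B$, then $B(V)/IB(V)=(B/I)(V)$. In particular,
$IB(V)\cap B=I$.

The next lemma is due to Gilmer and Heinzer \cite{GH}. We recall the proof
because we need its description of the prime ideals.

\begin{lemma}
\label{Nagata}Let $B$ be noetherian and $V$ non-empty. Every prime ideal of
$B(V)$ is generated by a prime ideal of $B[W]$ for some finite $W\subseteq V$.
Hence $B(V)$ is noetherian.
\end{lemma}

\begin{proof}
Let $P$ be a prime ideal of $B[V]$ containing no primitive polynomial. Suppose
that the coefficients of $f_{0},\dots,f_{r}\in P$ together generate $B$. Then
$\sum_{i}x^{iN}f_{i}\in P$ is primitive for $x\in V$ and $N$ large, which is
impossible. So $P\subseteq\mathfrak{m}B[V]$ for a maximal ideal $\mathfrak{m}$
of $B$.

The prime ideals $(P\cap B[W])B[V]$, with $W$ finite, form a directed family
with union $P$. A finite strict chain in this family contracts to a strict chain
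of primes inside $\mathfrak{m}B[W]$ for some finite $W$. Its length is therefore
at most $\hgt\mathfrak{m}B[W]=\hgt\mathfrak{m}$. Thus the family has a largest
member, which is $P$. The last assertion follows from Cohen's theorem.
\end{proof}

\bigskip

For elements $a,b$ of a commutative ring $Z$, the \textit{quaternion algebra}
$Q_{Z}(a,b)$ is the $Z$-algebra with generators $u,v$ and relations
\[
u^{2}=u+a,\qquad v^{2}=b,\qquad vu=(1-u)v.
\]
It is free over $Z$ with basis $1,u,v,uv$. Put $e=[u,v]=(2u-1)v$. Then $ve=-ev$,
and $\lambda:=e^{2}=-(1+4a)b$ belongs to $Z$. Suppose that, in some $Z$-algebra
containing $Q_{Z}(a,b)$, we have $w=w_{0}+w_{1}u+w_{2}v+w_{3}uv$, where each
$w_{i}$ commutes with $u$ and $v$. Then $[u,w]=(w_{2}+w_{3}u)e$ and
$[w,v]=w_{1}e+w_{3}ev$. This gives the identities
\begin{equation}
\begin{aligned}
\lbrack u,w]\,e&=\lambda(w_{2}+w_{3}u),\\
[w_{2}+w_{3}u,v]\,e&=\lambda w_{3},\\
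[w,v]\,e&=\lambda(w_{1}-w_{3}v).
\end{aligned}
\label{decode}
\end{equation}

\begin{lemma}
\label{division}Let $\kappa$ be a rational function field over some field, in a
set of indeterminates which includes distinct elements $a_{i},b_{i}$
$(i\in G)$. Then the tensor product over $\kappa$ of the algebras
$Q_{\kappa}(a_{i},b_{i})$, $i\in G$, is a division ring.
\end{lemma}

\begin{proof}
We may assume that $G$ is finite. Write $\kappa=\kappa'(a_{i},b_{i}:i\in G)$.
Start with the polynomial ring $\kappa'[u_{i}:i\in G]$ and adjoin commuting skew
polynomial variables $v_{i}$, where $v_{i}$ acts by $u_{i}\mapsto1-u_{i}$ and
fixes the other $u_{j}$. The result is a domain. It is free of rank $4^{|G|}$
over the central polynomial subring generated over $\kappa'$ by the elements
$a_{i}=u_{i}^{2}-u_{i}$ and $b_{i}=v_{i}^{2}$. Inverting the non-zero elements
of this subring gives the tensor product in question. So the latter is a
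finite-dimensional domain over $\kappa$, hence a division ring.
\end{proof}

\section{Finitely generated noetherian rings with prescribed centre}

In this section $B$ is a countable commutative noetherian ring. We first define
the ring $R$. Four propositions then establish its properties, and these are
collected in Theorem \ref{main}.

Let $\Lambda=\{1,2,3,\dots\}\times\mathbb{Z}$. Take independent indeterminates
$V=\{a_{i},b_{i},y_{i}:i\in\Lambda\}$ and put
\[
Z=B(V),\qquad C=\bigotimes_{i\in\Lambda}Q_{Z}(a_{i},b_{i}),
\]
the tensor product being over $Z$. We write $u_{i},v_{i},e_{i},\lambda_{i}$ for
the elements $u,v,e,\lambda$ of the $i$-th factor. Each
$\lambda_{i}=-(1+4a_{i})b_{i}$ is a primitive polynomial, and so is a unit of
$Z$. For $F\subseteq\Lambda$, let $C_{F}$ be the tensor product of the factors
indexed by $F$. Then $C_{F}$ is a free $Z$-module, with a \textit{standard
basis} of monomials in the $u_{i}$ and $v_{i}$, and
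$C=C_{F}\otimes_{Z}C_{\Lambda\setminus F}$. When $n$ is a positive integer, the
subscript $n$ on any of $a,y,u,v,e,\lambda$ stands for the index $(n,0)$.

Let $\sigma$ be the $B$-algebra automorphism of $C$ which replaces the index
$(n,j)$ by $(n,j+1)$ in each of $a,b,y,u,v$. Let $\partial$ be the $B$-linear
derivation of $Z$ with
\[
\partial(y_{(n,j)})=y_{(n+1,j)},\qquad\partial(a_{i})=\partial(b_{i})=0.
\]
Since $\partial$ annihilates the structure constants of the standard basis, it
extends to a derivation of $C$ with $\partial(u_{i})=\partial(v_{i})=0$. It
commutes with $\sigma$.

The ring $Z$ is countable, so we may list its elements as $c_{1},c_{2},\dots$.
Put $g_{0}=0$ and $\mu_{0}=1$, and for $n\geq1$ put
\[
g_{n}=u_{n+1}u_{n}+v_{n+1}v_{n}+c_{n}u_{n}v_{n},\qquad
\mu_{n}=(\lambda_{1}\cdots\lambda_{n})^{2}.
\]
The element $\sigma^{j}(\mu_{n}^{-1}g_{n})$ lies in $C_{\{(n,j),(n+1,j)\}}$.
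Hence each $w\in C$ commutes with all but finitely many of these elements, and
\[
\delta(w)=\partial(w)+\sum_{n\geq1}\sum_{j\in\mathbb{Z}}
[\sigma^{j}(\mu_{n}^{-1}g_{n}),w]
\]
defines a $B$-linear derivation of $C$. It commutes with $\sigma$ and agrees
with $\partial$ on $Z$. We extend it to $C[s^{\pm1};\sigma]$ by $\delta(s)=0$,
and define
\[
R=C[s^{\pm1};\sigma][t;\delta].
\]
Thus $st=ts$, while $sw=\sigma(w)s$ and $tw=wt+\delta(w)$ for $w\in C$.

\begin{proposition}
\label{generation}The elements $s,s^{-1},t,u_{1},v_{1}$ generate $R$ as a ring.
\end{proposition}

\begin{proof}
Let $A$ be the subring that they generate. Then $A\cap C$ is closed under
$\sigma$, $\sigma^{-1}$ and $\delta$. Suppose that $A$ contains $g_{n-1}$ and
all $u_{m},v_{m}$ with $m\leq n$, as it does for $n=1$. Then $A$ also contains
$e_{n}$, $\lambda_{n}$ and $\mu_{n-1}$.

Let $w$ be $u_{n}$ or $v_{n}$. Only two terms in the definition of $\delta(w)$
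can be non-zero, and
\[
\delta(w)=\mu_{n-1}^{-1}[g_{n-1},w]+\mu_{n}^{-1}[g_{n},w].
\]
Consequently
\[
\lambda_{n}^{-2}[g_{n},w]=\mu_{n-1}\delta(w)-[g_{n-1},w]\in A.
\]
We apply (\ref{decode}) to $g_{n}$, whose coefficients are $w_{0}=0$,
$w_{1}=u_{n+1}$, $w_{2}=v_{n+1}$ and $w_{3}=c_{n}$. The first and third
identities give
\[
\lambda_{n}^{-1}(v_{n+1}+c_{n}u_{n})\in A,\qquad
\lambda_{n}^{-1}(u_{n+1}-c_{n}v_{n})\in A.
\]
The second identity then gives
\[
c_{n}=[\lambda_{n}^{-1}(v_{n+1}+c_{n}u_{n}),v_{n}]\,e_{n}\in A.
\]
Since $\lambda_{n}\in A$, it follows that $v_{n+1}$ and $u_{n+1}$ belong to $A$,
and hence so does $g_{n}$.

By induction, $A$ contains every $u_{n}$, $v_{n}$ and $c_{n}$. So it contains
$Z$ and, by applying powers of $\sigma$, all $u_{i},v_{i}$ with $i\in\Lambda$.
Therefore $C\subseteq A$ and $A=R$.
\end{proof}

\begin{proposition}
\label{noetherian}The rings $C$ and $R$ are noetherian. If $B$ is a domain, then
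so are $C$ and $R$.
\end{proposition}

\begin{proof}
It is enough to prove both statements for $C$. If $B$ is a domain, then so is
$Z$. The free $Z$-module $C$ then embeds in $C\otimes_{Z}\operatorname{Frac}Z$,
which is a division ring by Lemma \ref{division}.

We show that $C$ is left noetherian; the argument on the right is the same.
Suppose that it is not. As $Z$ is noetherian by Lemma \ref{Nagata}, there is an
ideal $P$ of $Z$ which is maximal subject to $C/PC$ not being left noetherian.
This ideal is prime. Indeed, if $xx'\in P$ with $x,x'\in Z\setminus P$, then the
submodule of $C/PC$ generated by $x$ is an image of $C/(P+x'Z)C$, and the factor
module is $C/(P+xZ)C$. Both are noetherian, a contradiction.

Use bars for reduction modulo $P$, and let $\kappa$ be the field of fractions of
$\overline{Z}$. By Lemma \ref{Nagata}, there is a finite $F\subseteq\Lambda$
such that $P$ is generated by a prime ideal $P_{0}$ of $B[W]$, where
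$W=\{a_{i},b_{i},y_{i}:i\in F\}$. Hence $\kappa$ is the rational function field
in the indeterminates $V\setminus W$ over the field of fractions of
$B[W]/P_{0}$. By Lemma \ref{division},
$\overline{C}_{\Lambda\setminus F}\otimes\kappa$ is a division ring. The ring
$\overline{C}\otimes\kappa$ is finite-dimensional over it, and so is left
noetherian.

Now let $L$ be a left ideal of $\overline{C}$. Choose finitely many elements of
$L$ which generate the left ideal $L\otimes\kappa$ of
$\overline{C}\otimes\kappa$. They lie in $\overline{C}_{G}$ for some finite
$G\subseteq\Lambda$. Let $L_{0}$ and $L'$ be the left ideals that they generate
in $\overline{C}_{G}$ and in $\overline{C}$, respectively. Then $L/L'$ is a
torsion $\overline{Z}$-module, and
\[
\overline{C}/L'\cong(\overline{C}_{G}/L_{0})\otimes_{\overline{Z}}
\overline{C}_{\Lambda\setminus G}.
\]
Let $T$ be the $\overline{Z}$-torsion submodule of $\overline{C}_{G}/L_{0}$. It
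is finitely generated over $\overline{Z}$, so $zT=0$ for some non-zero
$z\in\overline{Z}$. Since $\overline{C}_{\Lambda\setminus G}$ is free over
$\overline{Z}$, the torsion submodule of $\overline{C}/L'$ is
$T\otimes\overline{C}_{\Lambda\setminus G}$. This is a finitely generated module
over $\overline{C}/z\overline{C}$, hence is noetherian by the maximality of $P$.
Its submodule $L/L'$ is therefore finitely generated, and so is $L$. Thus
$\overline{C}$ is left noetherian, contrary to the choice of $P$.
\end{proof}

\bigskip

To determine the ideals of $R$, we begin with those of its subrings $C$ and $Z$.

\begin{proposition}
\label{descent}(a) The centre of $C$ is $Z$, and $J=(J\cap Z)C$ for every ideal
$J$ of $C$.

(b) The fixed ring of $\sigma$ in $Z$ is $B$, and $J=(J\cap B)Z$ for every ideal
$J$ of $Z$ with $\sigma(J)=J$.
\end{proposition}

\begin{proof}
(a) Let $w\in C_{F}$, where $F$ is finite, and let $i\in F$. Write
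$w=w_{0}+w_{1}u_{i}+w_{2}v_{i}+w_{3}u_{i}v_{i}$ with coefficients in
$C_{F\setminus\{i\}}$. Since $\lambda_{i}$ is a unit, (\ref{decode}) shows that
an ideal containing $w$ contains $w_{3},w_{2},w_{1}$, and hence also $w_{0}$. It
also shows that $w=w_{0}$ if $w$ is central. Both assertions follow by induction
on $|F|$.

(b) Since $Z$ is noetherian, $J$ is generated by $J_{1}=J\cap B(W)$ for some
finite $W\subseteq V$. Choose $j$ so that $W'=\sigma^{j}(W)$ is disjoint from
$W$. As $\sigma^{j}(J)=J$, the ideal $J$ is also generated by $J\cap B(W')$, and
so by the polynomials $f\in J\cap B[W']$. By (N1) and (N2), the ring
\[
Z/J=(B(W)/J_{1})(V\setminus W)
\]
contains the polynomial ring $(B(W)/J_{1})[W']$. Hence every coefficient of such
an $f$ lies in $J_{1}\cap B$. This proves that $J=(J\cap B)Z$.

Finally, let $z\in Z$ be fixed by $\sigma$. Then $z\in B(W)\cap B(W')$ for two
disjoint finite sets $W,W'$. Write $zg=f$ with $f,g\in B[W']$ and $g$ primitive.
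Comparing coefficients in $B(W)[W']$, we get $z\beta\in B$ for each coefficient
$\beta$ of $g$. These coefficients generate the unit ideal of $B$, so $z\in B$.
\end{proof}

\begin{proposition}
\label{ideals}The centre of $R$ is $B$. The maps $I\mapsto IR$ and
$J\mapsto J\cap B$ are mutually inverse bijections between the ideals of $B$ and
the ideals of $R$.
\end{proposition}

\begin{proof}
Put $S=C[t;\delta]$, so that $R=\bigoplus_{j\in\mathbb{Z}}Ss^{j}$. We need two
commutator computations.

First, the elements $a_{i}$ are central in $S$. So, for
$f=\sum_{j}f_{j}s^{j}$ with $f_{j}\in S$,
\begin{equation}
[a_{1},f]=\sum_{j\neq0}(a_{(1,0)}-a_{(1,j)})f_{j}s^{j}.\label{first}
\end{equation}
Each difference appearing here is primitive, and hence is a unit of $Z$.

Second, let $f=\sum_{m=0}^{d}f_{m}t^{m}\in S$, where $f_{m}\in C$, $f_{d}\neq0$
and $d\geq1$. The coordinates of the $f_{m}$ in the standard basis of $C$ lie in
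$B(W)$ for some finite $W\subseteq V$. Choose $n$ so that $y_{r}\notin W$ for
all $r\geq n$. Since
$t^{m}y_{n}=\sum_{l=0}^{m}\binom{m}{l}y_{n+l}t^{m-l}$, the commutator
$[f,y_{n}]$ has degree less than $d$ in $t$, and its constant term is
\begin{equation}
f_{1}y_{n+1}+\cdots+f_{d}y_{n+d}.\label{second}
\end{equation}
This is non-zero by (N1), whatever the characteristic of $B$.

A central element of $R$ lies in $S$ by (\ref{first}), and then in $C$ by
(\ref{second}). As it commutes with $C$ and with $s$, it lies in $B$ by
Proposition \ref{descent}. Conversely, $B$ is central because $\sigma$ and
$\delta$ are $B$-linear.

Let $I$ be an ideal of $B$. By (N2) and the freeness of $R$ over $Z$, the ring
$R/IR$ is the ring obtained from $B/I$ by the same construction, using the
images of the $c_{n}$. In particular, $IR\cap B=I$.

Now let $J$ be an ideal of $R$ and put $I=J\cap B$. Since $s$ is a unit,
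$\sigma(J\cap Z)=J\cap Z$, and so $J\cap Z=IZ$ by Proposition
\ref{descent}(b). To show that $J=IR$, we pass to $R/IR$. Thus we may assume
that $J\cap Z=0$, and we must prove that $J=0$. Note that $J\cap C=0$ by
Proposition \ref{descent}(a).

Suppose that $J\neq0$. Choose a non-zero $f=\sum_{j}f_{j}s^{j}\in J$ with as few
non-zero terms as possible. Multiplying by a power of $s$, we may assume that
$f_{0}\neq0$. The element (\ref{first}) lies in $J$ and has fewer terms, so it
is zero. Hence $f\in S$, and $J\cap S\neq0$. A non-zero element of $J\cap S$ of
least degree in $t$ has degree at least $1$, because $J\cap C=0$. Its commutator
with a suitable $y_{n}$ is then a non-zero element of $J\cap S$ of smaller
degree, by (\ref{second}). This contradiction completes the proof.
\end{proof}

\bigskip

These propositions yield the following characterization.

\begin{theorem}
\label{main}For a commutative ring $B$, the following are equivalent:

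(i) $B$ is countable and noetherian;

(ii) $B$ is the centre of a left and right noetherian ring $R$ which is finitely
generated as a ring, and for which $I\mapsto IR$ is a bijection from the ideals
of $B$ to the ideals of $R$.

When these conditions hold, $R$ can be chosen so that it is generated by five
elements, the map $P\mapsto PR$ is a homeomorphism $\Spec B\to\Spec R$, and
every prime factor ring of $R$ is a domain.
\end{theorem}

\begin{proof}
Assume (ii). A finitely generated ring is countable, so $B$ is countable. A
strictly ascending chain of ideals of $B$ extends to a strictly ascending chain
of ideals of $R$, so $B$ is noetherian.

Assume (i), and let $R$ be the ring constructed above. Propositions
\ref{generation}, \ref{noetherian} and \ref{ideals} give (ii), with five
generators. The bijection $I\mapsto IR$ and its inverse preserve inclusions, and
$(IR)(I'R)=II'R$. Hence it matches prime ideals with prime ideals, and closed
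sets with closed sets in the Zariski topologies. If $P$ is a prime ideal of $B$,
then $R/PR$ is obtained from the domain $B/P$ by the same construction. It is a
domain by Proposition \ref{noetherian}.
\end{proof}

\begin{remark}
\label{affine}If $B$ is an algebra over a field $k$, then $k$ is central in $R$.
So $R$ is an affine $k$-algebra, even when neither $B$ nor $k$ is finitely
generated in any sense.
\end{remark}

\section{Classical Krull dimension of affine noetherian algebras}

To apply Theorem \ref{main} we need countable commutative noetherian domains of
each countable dimension, over a prescribed field. These come from the
localizations of polynomial rings studied in \cite{GR} and \cite{Gu}. The two
lemmas below are a version of that known construction. We give proofs so as to
keep track of the base field and of countability.

Call a non-empty family $\mathcal{F}$ of finite subsets of a set $X$
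\textit{well-founded} if it is closed under taking subsets and has no infinite
strictly ascending chain. Write $\rho(E)$ for the rank of $E$ in
$(\mathcal{F},\subseteq)$, and put $\rho(\mathcal{F})=\rho(\emptyset)$. Let $k$
be a field and regard $X$ as a set of indeterminates. For $E\in\mathcal{F}$, let
$\mathfrak{p}_{E}$ be the prime ideal of $k[X]$ generated by $E$. We denote by
$k_{\mathcal{F}}$ the localization of $k[X]$ at the complement of
$\bigcup_{E\in\mathcal{F}}\mathfrak{p}_{E}$.

\begin{lemma}
\label{commutative}If $\mathcal{F}$ is well-founded, then $k_{\mathcal{F}}$ is a
noetherian domain and $\clK k_{\mathcal{F}}=\rho(\mathcal{F})$.
\end{lemma}

\begin{proof}
The primes of $k_{\mathcal{F}}$ correspond to the primes $P$ of $k[X]$ contained
in $\bigcup_{E}\mathfrak{p}_{E}$. We first show that such a $P$ is contained in
a single $\mathfrak{p}_{E}$. For finite $F\subseteq X$, put
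\[
\mathcal{G}_{F}=\{E\in\mathcal{F}:E\subseteq F,\ P\cap k[F]\subseteq
\mathfrak{p}_{E}\}.
\]
A polynomial in $k[F]$ lies in $\mathfrak{p}_{E}$ if and only if it lies in
$\mathfrak{p}_{E\cap F}$. So the finite set $\mathcal{G}_{F}$ is non-empty by
prime avoidance, and $E\mapsto E\cap F$ maps $\mathcal{G}_{F'}$ to
$\mathcal{G}_{F}$ whenever $F\subseteq F'$. An inverse limit of non-empty finite
sets is non-empty. Hence there is a set $E\subseteq X$ with
$E\cap F\in\mathcal{G}_{F}$ for every finite $F$. As $\mathcal{F}$ is
well-founded, $E$ is finite. Thus $E\in\mathcal{F}$ and
$P\subseteq\mathfrak{p}_{E}$.

The localization of $k[X]$ at $\mathfrak{p}_{E}$ is the localization of
$k(X\setminus E)[E]$ at the ideal generated by $E$. It is noetherian of
dimension $|E|$. Hence $\hgt P\leq|E|$, and the localization of $P$ is generated
by $P\cap k[F]$ for some finite $F$. The primes $P$ and $(P\cap k[F])k[X]$ lie
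in $\mathfrak{p}_{E}$ and have the same localization, so they are equal. By
Cohen's theorem, $k_{\mathcal{F}}$ is noetherian.

The map $E\mapsto\mathfrak{p}_{E}$ is strictly increasing, so
$\clK k_{\mathcal{F}}\geq\rho(\mathcal{F})$. For the reverse inequality, put
\[
d(P)=\max\{\rho(E)+(|E|-\hgt P):E\in\mathcal{F},\ P\subseteq\mathfrak{p}_{E}\}.
\]
To see that the maximum exists, let $P$ be generated in $k[F]$ with $F$ finite.
If $P\subseteq\mathfrak{p}_{E}$, then $P\subseteq\mathfrak{p}_{E\cap F}$ and
$\rho(E\cap F)\geq\rho(E)+|E\setminus F|$. So only the finitely many subsets of
$F$ need be considered. Taking $F=\emptyset$ gives $d(0)=\rho(\mathcal{F})$.

If $P\subsetneq P'$, then $\hgt P<\hgt P'$. Using a set $E$ at which the maximum
$d(P')$ is attained, we obtain $d(P)>d(P')$. It follows by induction that
$\rk(P)\leq d(P)$ for all $P$. Hence
$\clK k_{\mathcal{F}}=\rk(0)\leq\rho(\mathcal{F})$.
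\end{proof}

\begin{lemma}
\label{families}Every countable ordinal is $\rho(\mathcal{F})$ for some
well-founded family $\mathcal{F}$ on a countable set.
\end{lemma}

\begin{proof}
The family $\{\emptyset\}$ gives $0$. Given $\mathcal{F}$, choose a new point
$x$ and let $\mathcal{F}'$ consist of the sets $E$ and $E\cup\{x\}$ with
$E\in\mathcal{F}$. Induction on $\rho(E)$ shows that, in $\mathcal{F}'$, the set
$E\cup\{x\}$ has rank $\rho(E)$ and the set $E$ has rank $\rho(E)+1$. So
$\rho(\mathcal{F}')=\rho(\mathcal{F})+1$. Given well-founded families
$\mathcal{F}_{1},\mathcal{F}_{2},\dots$ on pairwise disjoint sets, their union
is well-founded and has rank $\sup_{n}\rho(\mathcal{F}_{n})$. The lemma follows
by transfinite induction.
\end{proof}

\begin{theorem}
\label{dimension}Let $k$ be a countable field and $\alpha$ an ordinal. The
following are equivalent:

(i) $\alpha$ is countable;

(ii) there is a left and right noetherian domain, generated as a $k$-algebra by
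five elements, whose classical Krull dimension is $\alpha$;

(iii) there is an affine noetherian $k$-algebra whose classical Krull dimension
is $\alpha$.
\end{theorem}

\begin{proof}
Assume (i). By Lemmas \ref{commutative} and \ref{families}, there is a countable
commutative noetherian domain $B=k_{\mathcal{F}}$ with $\clK B=\alpha$. The ring
$R$ of Theorem \ref{main} is a noetherian domain and a $k$-algebra on five
generators. Its prime spectrum is order-isomorphic to that of $B$, so
$\clK R=\alpha$. This proves (ii), and (ii) obviously implies (iii).

Assume (iii). The algebra is countable and its ideals are finitely generated, so
it has only countably many prime ideals. By induction, each of them has
countable rank. Hence $\alpha$, a supremum of countably many countable ordinals,
is countable.
\end{proof}

\begin{remark}
\label{uncountable}Countability of the field is essential to the method. When
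$B$ is a domain, the division ring of quotients of $R$ contains a rational
function field in infinitely many variables. Bell \cite{Be} proved that, for a
countably generated noetherian domain over an uncountable algebraically closed
field, every subfield of the division ring of quotients is a finitely generated
extension of the base field. We do not know whether an affine noetherian
$\mathbb{C}$-algebra can have infinite classical Krull dimension. We also make
no claim about finitely presented algebras.
\end{remark}

\section{Examples}

We describe the ideals of $R$ explicitly for three choices of $B$. Throughout,
$k$ is a countable field.

\begin{example}
Let $X=\{x_{n,m}:1\leq m\leq n\}$, and let $\mathcal{F}$ consist of the subsets
of the rows $\{x_{n,1},\dots,x_{n,n}\}$. Then $B=k_{\mathcal{F}}$ is Nagata's
example \cite{N}, and $\rho(\mathcal{F})=\omega$. The affine noetherian domain
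$R$ contains the $x_{n,m}$ as central elements. For each $n$ it has the chain of
prime ideals
\[
0\subsetneq x_{n,1}R\subsetneq x_{n,1}R+x_{n,2}R\subsetneq\cdots\subsetneq
x_{n,1}R+\cdots+x_{n,n}R.
\]
The last terms of these chains are all the maximal ideals of $R$. Thus $R$ has
exactly one maximal ideal of each height $n\geq1$, and $\clK R=\omega$.
\end{example}

\begin{example}
Add a new point $x$ to the preceding family, as in the proof of Lemma
\ref{families}. The resulting affine noetherian domain $R'$ has a central
element $x$ which lies in every maximal ideal. The ideal $xR'$ is prime, the
spectrum of $R'/xR'$ is that of Nagata's example over $k$, and
$\clK R'=\omega+1$. Repeating this step gives $\omega+n$ for each $n$, and the
disjoint union of the families so obtained gives $\omega\cdot2$.
\end{example}

\begin{example}
Let $B$ be the localization of $k[x]$ at $(x)$. Then $R$ is an affine noetherian
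domain whose centre is a discrete valuation ring, and whose complete list of
ideals is
\[
R\supsetneq xR\supsetneq x^{2}R\supsetneq\cdots\supsetneq0.
\]
Likewise, $B=\mathbb{Z}_{(p)}$ gives a finitely generated noetherian domain of
characteristic zero whose only non-zero ideals are the $p^{n}R$, $n\geq0$.
\end{example}

\end{document}
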